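# Finite-sample validity of nonparametric Bayesian risk with several independent inputs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bayesian risk optimization replaces an unknown expected cost by a posterior quantile. We show that, with Dirichlet posteriors, this quantile is a frequentist confidence bound at every sample size, for costs that add over independent inputs and are bounded on one side. For two inputs, one worst-case prior observation per input suffices. In particular, this gives a distribution-free interval for the difference of two bounded means. For $k$ inputs, it suffices also to replace the $\lceil\log_2k\rceil-1$ most favourable observations in each sample by the worst case. The bounds match the normal-theory bounds to first order. For binary data no replacement is needed for any $k$, and many nonlinear objectives are allowed. This proves the conjecture of Fay, Proschan and Brittain that melded intervals for the difference, ratio and odds ratio of two binomial proportions have guaranteed coverage.

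## 1. Introduction

Wu, Zhu and Zhou [15] study Bayesian risk optimization, which minimizes a posterior risk measure of the expected cost. For a parametric model, they show that the value-at-risk at level $\alpha$ is asymptotically the estimated cost plus $\Phi^{-1}(\alpha)$ standard errors. They close by asking how to choose $\alpha$, and what happens under a Dirichlet process prior.

One would like $\alpha$ to be a frequentist confidence level, for every sample size and every distribution. We prove such a statement for objectives that combine independently sampled inputs, such as strata, facilities or the arms of an experiment.

### 1.1 Previous results

*One sample.* Gaffke [5] conjectured that the Bayesian bootstrap [11], with one extra observation at zero, gives a valid test for a nonnegative mean. Learned-Miller and Thomas [7] proved special cases, and Vlassis and Thomas [14] proved the conjecture in 2026. Ming et al. [9] showed that the resulting interval is asymptotically efficient.

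*Several normal samples.* Taraldsen [13] recently proved that the Behrens–Fisher interval for a linear combination of normal means is conservative.

*Two binomial samples.* Fay, Proschan and Brittain [3] formed "melded" intervals from independent beta variables and conjectured that melding guarantees coverage. Fay, Mateja and Grieco [2] report that the conjecture is false for general models, and cite extensive numerical evidence for the binomial case.

*Several nonparametric samples.* Valid bounds can be built by union bounds, by pairing observations, or by union–intersection tests [12]. These constructions do not establish coverage of the posterior quantile. The theorem of [14] does not apply to it either, because each sample has its own random normalization. I know of no earlier distribution-free, finite-sample coverage theorem for this quantile with two or more samples.

### 1.2 New results

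A statistic $K$ is a *valid p-value* if $\mathbb P(K\le\delta)\le\delta$ for all $\delta\in(0,1)$. Write $\mathbb P^*$ for probability over posterior randomness with the data fixed, and set
$$\operatorname{VaR}_\delta(M)=\inf\{t:\mathbb P^*(M\le t)\ge\delta\}.$$

Let $X_{ji}$, for $1\le j\le k$ and $1\le i\le n_j$, be independent nonnegative variables with $\mathbb EX_{ji}\le\mu_j<\infty$. Given integers $d_j\ge1$, let $\widetilde X_{j1},\dots,\widetilde X_{jn_j}$ be sample $j$ with its $\min(d_j-1,n_j)$ largest entries replaced by zero. Let $(D_{j0},\dots,D_{jn_j})$ be independent $\operatorname{Dirichlet}(1,\dots,1)$ vectors, independent of the data. Put
$$
M=\sum_{j=1}^k\sum_{i=1}^{n_j}D_{ji}\widetilde X_{ji},\qquad \mu=\sum_{j=1}^k\mu_j .
$$

**Theorem 1.** *If $\sum_j2^{-d_j}\le1$, then $\mathbb P^*(M\le\mu)$ is a valid p-value. Consequently,*
$$\mathbb P\{\operatorname{VaR}_\delta(M)\le\mu\}\ge1-\delta .$$
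*For $k=2$ one may take $d_1=d_2=1$, so that no observation is altered. For any $k\ge2$ one may take $d_j=\lceil\log_2k\rceil$.*

For example, take two samples in $[0,1]$ with means $\mu_1,\mu_2$. Put $M_j^-=\sum_{i\ge1}D_{ji}X_{ji}$ and $M_j^+=M_j^-+D_{j0}$. Applying Theorem 1 to $(X_1,1-X_2)$ and to $(1-X_1,X_2)$ shows that
$$
\left[\operatorname{VaR}_{\delta/2}(M_1^--M_2^+),\ \operatorname{VaR}_{1-\delta/2}(M_1^+-M_2^-)\right]
$$
covers $\mu_1-\mu_2$ with probability at least $1-\delta$. This holds for all pairs of distributions and all sample sizes.

**Theorem 2.** *Let $N_j\sim\operatorname{Bin}(n_j,p_j)$, $1\le j\le k$, be independent, with $0<p_j<1$. Given the data, let $P_j^*\sim\operatorname{Beta}(N_j,n_j+1-N_j)$ be independent, with $P_j^*=0$ if $N_j=0$. Let $g:[0,1)^k\to\mathbb R$ be continuous and nondecreasing, and suppose that*
$$s\mapsto g(1-e^{-s_1},\dots,1-e^{-s_k})$$
*is quasi-concave on $[0,\infty)^k$. Then $\mathbb P^*\{g(P^*)\le g(p)\}$ is a valid p-value.*

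Every continuous nondecreasing quasi-concave $g$ qualifies, because $1-e^{-s}$ is concave. Examples are positively weighted sums and the reliability $\prod_jp_j$ of a series system.

To obtain the melded intervals, count failures in the second sample, with parameter $p_2'=1-p_2$. The difference, ratio and odds ratio become
$$
p_1+p_2'-1,\qquad \frac{p_1}{1-p_2'},\qquad \frac{p_1p_2'}{(1-p_1)(1-p_2')}.
$$
The first two are quasi-concave. The third equals $(e^{s_1}-1)(e^{s_2}-1)$, which is log-concave in $s$. In each case $\operatorname{VaR}_\delta(g(P^*))$ is the melded lower limit of [3], and upper limits follow by exchanging the samples. Thus **all three melded binomial intervals have guaranteed coverage at every level**.

For Bayesian risk optimization, consider
$$J(x)=\sum_{j=1}^k\mathbb E\,h_j(x,\xi_j),$$
where the costs are integrable and $h_j(x,\cdot)\le\bar h_j(x)$ for known $\bar h_j$. We observe independent i.i.d. samples $(\xi_{ji})_{i\le n_j}$. Under a Dirichlet process prior of total mass one, the posterior for input $j$ is $D_{j0}Q_j+\sum_{i\ge1}D_{ji}\delta_{\xi_{ji}}$, where $Q_j$ is drawn from the prior [4]. Charging the worst-case cost to $Q_j$ gives
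$$
J^+(x)=\sum_j\Big(D_{j0}\bar h_j(x)+\sum_{i\ge1}D_{ji}h_j(x,\xi_{ji})\Big).
$$
For $k\ge3$, also replace the $d_j-1$ smallest costs in sample $j$ by $\bar h_j(x)$, with $d_j$ as in Theorem 1.

**Corollary 3.**

1. *For every $x$, $\ \mathbb P\{J(x)\le\operatorname{VaR}_\alpha(J^+(x))\}\ge\alpha$. The same holds for conditional value-at-risk.*
2. *If the decision set is countable and $\sum_x(1-\alpha_x)\le\delta$, the bounds at levels $\alpha_x$ hold simultaneously with probability at least $1-\delta$. They therefore hold at any decision chosen from the data.*
3. *Suppose the costs have known lower bounds, and define $J^-$ symmetrically. If $J$ attains its minimum, then on any decision set*
$$\inf_x\operatorname{VaR}_\delta(J^-(x))\le\min_xJ(x)$$
*with probability at least $1-\delta$.*

*Proof.* Apply Theorem 1 to $X_{ji}=\bar h_j(x)-h_j(x,\xi_{ji})$. If $J(x)>\operatorname{VaR}_\alpha(J^+(x))$, then $\mathbb P^*(M\le\mu)\le1-\alpha$. Since conditional value-at-risk is at least value-at-risk, part 1 follows. Part 2 is a union bound. For part 3, apply Theorem 1 at a fixed minimizer of $J$. ∎

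The finite-sample guarantee costs nothing to first order.

**Proposition 4.** *Fix $k$ and the $d_j$. Suppose sample $j$ is i.i.d. with mean $\mu_j$ and variance $\sigma_j^2\in(0,\infty)$, and put $s_n^2=\sum_j\sigma_j^2/n_j$. As $\min_jn_j\to\infty$, almost surely*
$$
\operatorname{VaR}_\delta(M)=\sum_j\bar X_j+\Phi^{-1}(\delta)\,s_n+o(s_n).
$$
*In particular, the coverage tends to exactly $1-\delta$.*

Two limitations should be noted. I do not know whether the replacements in Theorem 1 can be omitted when $k\ge3$. Also, Corollary 3 requires the cost to be additive across the separately sampled inputs.

### 1.3 Method

Section 3 represents a sample of two-point variables exactly as a mixture of measures on chains. That section adapts the insertion argument of Vlassis and Thomas and sharpens their domination to an identity. The main new tool, in Section 4, merges two independent chains by an explicit flow on a grid. Sections 5 and 6 apply it repeatedly.

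## 2. Likelihood-ratio order and Dirichlet averages

For positive continuous functions on $\mathbb R$, write $f\preceq g$ if $g/f$ is nondecreasing. By convention, the zero function is comparable in both directions with every function. We never use transitivity through zero.

We use these standard facts [6].

- For fixed $g$, the sets $\{f:f\preceq g\}$ and $\{f:g\preceq f\}$ are closed under nonnegative linear combinations.
- Multiplication by a common positive function preserves $\preceq$. So does convolution with a log-concave density.
- For probability densities, $\preceq$ implies stochastic order.
- If a variable has a positive log-concave density, adding an independent nonnegative variable moves that density up in $\preceq$. Adding a nonpositive variable moves it down.
- Convolution with a Gaussian density does not increase the number of sign changes.

Linear images and convolutions of log-concave laws are log-concave [10]. We write $F\star G$ for the distribution function of an independent sum, and $f*g$ for convolution of functions.

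For a nonempty list $W=(w_1,\dots,w_m)$, let $Y_W=\sum_iw_iD_i$, where $D$ is uniform on the simplex. The order of the list is irrelevant, and commas denote concatenation. Fix $\varepsilon>0$. Let $F_W$ and $f_W$ be the distribution function and density of $Y_W$ plus independent $N(0,\varepsilon^2)$ noise. Then $f_W$ is positive and log-concave. The noise avoids degeneracies and will be removed at the end.

The next lemma collects properties of B-splines; see [1] for background.

**Lemma 5.** *Let $W$ have $m\ge1$ entries, and let $x\le y$.*

(a) $F_{W,x}-F_{W,y}=\dfrac{y-x}{m+1}\,f_{W,x,y}$.

(b) $f_{W,x}\preceq f_{W,y}$.

(c) *If $x\le\min W$, then $f_{W,x}\preceq f_W$. If $y\ge\max W$, then $f_W\preceq f_{W,y}$.*

*Proof.* By continuity we may assume that all entries are distinct.

(a) The Hermite–Genocchi formula says that $\mathbb E\varphi^{(m-1)}(Y_W)=(m-1)!\,\varphi[W]$, where $\varphi[W]$ is the divided difference. The recursion for divided differences gives
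$$
\mathbb E\varphi^{(m)}(Y_{W,y})-\mathbb E\varphi^{(m)}(Y_{W,x})
=\frac{y-x}{m+1}\,\mathbb E\varphi^{(m+1)}(Y_{W,x,y}).
$$
Take $\varphi^{(m)}(t)=\Phi((s-t)/\varepsilon)$.

For (b) and (c), let $g_V$ be the unsmoothed density of $Y_V$, where $V$ has $N\ge2$ entries. It is a compactly supported spline whose $(N-2)$th derivative is a step function with jumps at the entries of $V$. By Rolle's argument, differentiating a nonzero compactly supported spline increases the number of sign changes by at least one. This remains true when the derivative is a signed measure.

(b) For $c>0$, put $h=g_{W,y}-cg_{W,x}$. Then $h^{(m-1)}$ is a step function on $m+1$ intervals, so it has at most $m$ sign changes. Hence $h$ has at most one, and so does $f_{W,y}-cf_{W,x}$. As this holds for every $c$, the ratio $f_{W,y}/f_{W,x}$ is monotone. Comparing means shows that it is nondecreasing.

(c) By reflection and translation, it suffices to treat $x=0<\min W$. If $m=1$, then $f_{W,0}$ is a mixture of left translates of the Gaussian density $f_W$, and the claim follows.

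Let $m\ge2$ and $g=g_{W,0}$. The variable $Y_{W,0}$ is distributed as $Y_W$ times an independent $\operatorname{Beta}(m,1)$ variable. Hence
$$mg_W(s)=(m-1)g(s)-sg'(s).$$
For $h=m(g_W-cg)$, it follows that
$$h^{(m-1)}=c'g^{(m-1)}-s\,g^{(m)}$$
for some constant $c'$.

By Rolle's argument, $g^{(m-1)}$ alternates in sign on its $m$ intervals. The measure $-s\,g^{(m)}$ has no atom at zero. At the right end of each interval it has an atom with the sign of $g^{(m-1)}$ on that interval. So $h^{(m-1)}$ has $m-1$ sign changes if $c'\ge0$, and $m$ if $c'<0$. Thus $h$ has at most one sign change, and we conclude as in (b). ∎

## 3. An exact representation of one sample

Let $u_i<0<v_i$ for $1\le i\le n$. Let $\pi$ be the law of independent mean-zero variables taking values in the sets $\{u_i,v_i\}$.

For a permutation $\sigma$, let $S_r$ be the outcome in which coordinates $\sigma(1),\dots,\sigma(r)$ are high and the others are low. To step $r\in\{1,\dots,n\}$ attach the list
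$$
W_r=(S_r,u_{\sigma(r)})=(S_{r-1},v_{\sigma(r)}),
$$
which contains both values of the coordinate that changes.

Put $\tau(W)=\mathbb P(Y_W\le0)$, and set $t_0=1$, $t_r=\tau(W_r)$ and $t_{n+1}=0$. The sequence $t_r$ is nonincreasing, because $W_{r+1}$ arises from $W_r$ by raising one entry. Let $\nu_\sigma$ give mass $t_r-t_{r+1}$ to $S_r$.

**Lemma 6.** *The law $\pi$ is a mixture of the measures $\nu_\sigma$.*

*Proof.* Let $Z_W=\sum_iw_iE_i$, with independent unit exponentials $E_i$. Then $\tau(W)=\mathbb P(Z_W\le0)$, and zero entries have no effect. Let $\psi(W)$ be the density of $Z_W$ at zero. This density is continuous whenever $W$ has at least two nonzero entries, as it does in every use below. Partial fractions in the characteristic functions give
$$
\tau(W,x)-\tau(W,y)=(y-x)\,\psi(W,x,y),\tag{1}
$$
$$
(y-x)\,\tau(W,x,y)=y\,\tau(W,y)-x\,\tau(W,x).\tag{2}
$$

We use induction on $n$. For $n=1$, we have $t_1=-u_1/(v_1-u_1)$, which is the probability of the high value.

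Now add an independent coordinate with values $u<0<v$, which is high with probability $p=-u/(v-u)$. It suffices to represent the product of its law with a single $\nu_\sigma$.

For $1\le r\le n$, define $q_r\in(0,1)$ by
$$
q_r\,\tau(W_r,v)+(1-q_r)\,\tau(W_r,u)=t_r.\tag{3}
$$
With $Z=Z_{W_r}$, this says that
$$
\frac{q_r}{1-q_r}=\frac{\mathbb E[e^{Z/u};\,Z>0]}{\mathbb E[e^{Z/v};\,Z\le0]}.
$$
For $1\le r<n$, the variable $Z_{S_r}$ has a positive log-concave density. We obtain $Z_{W_r}$ from it by adding a negative variable, and $Z_{W_{r+1}}$ by adding a positive one. Their densities are therefore ordered by $\preceq$, so $q_r\le q_{r+1}$. Set $q_0=0$ and $q_{n+1}=1$.

By (1) and (3), $q_r=p\,\psi(W_r,u)/\psi(W_r,u,v)$. Let $S$ be $S_{r-1}$ or $S_r$, and write $W_r=(S,z)$. Then
$$
q_r\big[\tau(W_r,v)-\tau(S,u,v)\big]=p\big[t_r-\tau(S,u)\big],\tag{4}
$$
since (1) shows that both sides equal $p(u-z)\psi(W_r,u)$.

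Identity (4) extends to both ends. For $r=0$ and $S=S_0$, both sides are zero. For $r=n+1$ and $S=S_n$, interpret $\tau(W_{n+1},v)$ as zero. Then (4) follows from (2) and $\tau(S_n,v)=0$.

Insert the new coordinate after the first $I$ entries of $\sigma$, where $\mathbb P(I=r)=q_{r+1}-q_r$ for $0\le r\le n$. Old step $r$ now has list $(W_r,v)$ with probability $q_r$, and list $(W_r,u)$ otherwise. The inserted step has list $(S_I,u,v)$.

By (3), the old coordinates still have law $\nu_\sigma$ under this mixture. The mass of the outcome $(S_r,v)$ is
$$
q_r\tau(W_r,v)+(q_{r+1}-q_r)\tau(S_r,u,v)-q_{r+1}\tau(W_{r+1},v).
$$
Applying (4) at $r$ and at $r+1$, both with $S=S_r$, shows that this equals $p(t_r-t_{r+1})$. The mixture is therefore the required product law. ∎

## 4. Merging two chains

### 4.1 Chain domination

Let $K\ge0$ be nonincreasing on a finite partially ordered set. The *$K$-measure* of a chain $x^0<\dots<x^R$ gives mass $K(x^r)-K(x^{r+1})$ to $x^r$ for $r<R$, and mass $K(x^R)$ to $x^R$.

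An *up-set* is an upward closed set. The $K$-measure of an up-set $U$ is the value of $K$ at the first point of the chain in $U$, or zero if there is none.

Call a measure $\nu$ *$K$-dominated* if some mixture $\nu'$ of $K$-measures of chains satisfies $\nu(U)\le\nu'(U)$ for all up-sets $U$. In that case
$$
\nu(U)\le\max_UK\qquad\text{for every nonempty up-set }U.\tag{5}
$$

Refining a chain cannot decrease its measure of an up-set. Also, domination on up-sets passes to product measures: replace one factor at a time, using that sections of up-sets are up-sets.

### 4.2 The merging lemma

A *ladder* is a sequence $(H_r,\bar H_r,a_r)_{r=0}^R$ of the following kind. The functions $H_r,\bar H_r$ are distribution functions with positive continuous densities. Each $a_r$ is positive, continuous, bounded and integrable, and
$$\bar H_r-H_r=c_ra_r\quad\text{for some }c_r\ge0.$$
Each difference $H_r-H_{r+1}$ and $\bar H_r-\bar H_{r+1}$ is either everywhere positive or identically zero. Finally:

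- **(L1)** $a_r\preceq H_r'$.
- **(L2)** $a_r\preceq a_{r+1}$.
- **(L3)** $c_ra_r\preceq H_r-H_{r+1}$ and $\bar H_r-\bar H_{r+1}\preceq a_{r+1}$.

The *measure of the ladder* gives mass $H_r(0)-H_{r+1}(0)$ to $r$, where $H_{R+1}=0$. In our applications, $H_r$ determines sampling probabilities, and $\bar H_r$ is the more cautious posterior used for inference.

**Lemma 7.** *Let $(H_r,\bar H_r,a_r)_{r\le R}$ and $(G_l,\bar G_l,b_l)_{l\le L}$ be ladders. The product of their measures is $K$-dominated, where*
$$K(r,l)=(\bar H_r\star\bar G_l)(0).$$

*Proof.* On the grid $\{0,\dots,R\}\times\{0,\dots,L\}$, define
$$
\theta(r,l)=\frac{\int_0^\infty a_r(-y)b_l(y)\,dy}{\int_{\mathbb R}a_r(-y)b_l(y)\,dy}.
$$
By (L2), $\theta$ is nonincreasing in $r$ and nondecreasing in $l$. Set $\theta(R+1,l)=0$ for $l\le L$, and $\theta(r,L+1)=1$ for $r\le R$.

For independent $X\sim H_r$ and $Y\sim G_l$, put
$$
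\begin{aligned}
A(r,l)&=\theta(r,l)\,\mathbb P(X+Y\le0)-\mathbb P(Y>0,\ X+Y\le0),\\
B(r,l)&=(1-\theta(r,l))\,\mathbb P(X+Y\le0)-\mathbb P(X>0,\ X+Y\le0).
\end{aligned}
$$
Set $A=B=0$ when $r>R$ or $l>L$. Then
$$A(r,l)+B(r,l)=H_r(0)G_l(0).\tag{6}$$

**Step 1: local inequalities.** We show that at every grid point
$$
\begin{aligned}
A(r,l)-A(r+1,l)&\le[\theta(r,l)-\theta(r+1,l)]\,K(r,l),\\
B(r,l)-B(r,l+1)&\le[\theta(r,l+1)-\theta(r,l)]\,K(r,l).
\end{aligned}\tag{7}
$$
Exchanging the ladders exchanges $A$ with $B$ and $\theta$ with $1-\theta$. So it suffices to prove the first inequality.

Write $\theta=\theta(r,l)$ and $\theta'=\theta(r+1,l)$. For bounded $f\ge0$, let
$$
\Lambda_t(f)=\int f(-y)\,(\mathbf 1_{y>0}-t)\,G_l'(y)\,dy .
$$
This is linear in $f$ and nonincreasing in $t$. Since $A(r,l)=-\Lambda_\theta(H_r)$, we have
$$
(\theta-\theta')(\bar H_r\star G_l)(0)-A(r,l)+A(r+1,l)
=\Lambda_{\theta'}(\bar H_r-H_{r+1})-\Lambda_\theta(\bar H_r-H_r).
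$$
Also $(\bar H_r\star G_l)(0)\le K(r,l)$. Putting $\phi=\bar H_r-H_r$ and $m=H_r-H_{r+1}$, it remains to show that
$$\Lambda_{\theta'}(\phi+m)\ge\Lambda_\theta(\phi).\tag{8}$$

If $r=R$, then $\theta'=0$, and $\Lambda_0(\phi+m)\ge\Lambda_0(\phi)\ge\Lambda_\theta(\phi)$. If $\phi+m=0$, there is nothing to prove. So assume that $r<R$ and $\phi+m\ne0$.

By (L1), the function $\omega=G_l'/b_l$ is nondecreasing. For positive $f$, consider the measure $f(-y)b_l(y)\,dy$. Let $z_f$ be its total mass. After normalizing it, let $t_f$ and $\omega_f$ be the means of $\mathbf 1_{y>0}$ and $\omega$. Then
$$
C(f):=\Lambda_{t_f}(f)=z_f\operatorname{Cov}(\mathbf 1_{y>0},\omega)\ge0,
$$
because both functions in the covariance are nondecreasing. Set $C(0)=0$.

Since $\phi=c_ra_r$, we have $\Lambda_\theta(\phi)=C(\phi)$. By (L3),
$$
\phi+m=c_{r+1}a_{r+1}+(\bar H_r-\bar H_{r+1})\preceq a_{r+1}.
$$
Hence $t_{\phi+m}\ge\theta'$, and so $\Lambda_{\theta'}(\phi+m)\ge C(\phi+m)$.

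It now suffices to show that $C(\phi+m)\ge C(\phi)$. This is clear if $\phi=0$ or $m=0$. Otherwise the law of total covariance gives
$$
C(\phi+m)=C(\phi)+C(m)+\frac{z_\phi z_m}{z_\phi+z_m}(t_\phi-t_m)(\omega_\phi-\omega_m).
$$
By (L3), $\phi\preceq m$. Thus $t_\phi\ge t_m$ and $\omega_\phi\ge\omega_m$. This proves (8), and hence (7).

**Step 2: a flow.** Give each grid point $(r,l)$ two incoming edges, with the following flows and charges.

| Tail of the edge | Flow | Charge |
|---|---|---|
| $(r,l-1)$ | $\theta(r,l)-\theta(r+1,l)$ | $A(r,l)-A(r+1,l)$ |
| $(r-1,l)$ | $\theta(r,l+1)-\theta(r,l)$ | $B(r,l)-B(r,l+1)$ |

All flows are nonnegative. Edges with tails outside the grid carry total flow $\theta(0,0)+1-\theta(0,0)=1$. At each grid point other than $(R,L)$, inflow and outflow both equal $\theta(r,l+1)-\theta(r+1,l)$.

Choose an entrance edge, and then successive outgoing edges, with probabilities proportional to flow. This gives a random increasing path ending at $(R,L)$, which uses each edge with probability equal to its flow.

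At each grid point, incoming charge minus outgoing charge is the mixed second difference of $A+B$. By (6), this is the product measure of that point. No edge leaves an up-set $U$. Therefore the product measure of $U$ equals the total charge of the edges entering $U$.

By (7), this total is at most
$$
\sum_{e\text{ entering }U}\operatorname{flow}(e)\,K(\operatorname{head}(e)).
$$
This sum is the expected $K$-measure of $U$ for the random path, as required. ∎

## 5. Proof of Theorem 1

Put $\zeta_j=-\mu_j$. First suppose that each $X_{ji}-\mu_j$ has mean zero and takes two values
$$\zeta_j\le u_{ji}<0<v_{ji}.$$
Order the centered outcomes $x=(x_1,\dots,x_k)$ coordinatewise.

For a list belonging to sample $j$, let $T$ replace one largest entry by $\zeta_j$. Put
$$V_j^d(x)=T^{d-1}(x_j,\zeta_j).$$
Given $x$, the variable $M-\mu$ is the independent sum of the averages $Y_{V_j^{d_j}(x)}$.

If $Q=(Q',t)$ is a list with largest entry $t$, then
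$$T(Q,y)=(Q',\min(y,t),\zeta_j).\tag{9}$$
Hence raising one coordinate of $x_j$ raises at most one entry of $V_j^d(x)$ and leaves the others unchanged.

For a set $I$ of samples and positive integers $e=(e_j)_{j\in I}$, define
$$
F^x_{I,e}=\mathop{\bigstar}_{j\in I}F_{V_j^{e_j}(x)},\qquad K_{I,e}(x)=F^x_{I,e}(0).
$$
The function $K_{I,e}$ is nonincreasing in $x$ and nondecreasing in $e$.

### 5.1 A ladder for one sample

Fix a sample and a permutation $\sigma$, and drop the index $j$. Use the notation of Section 3, and put $W_0=(S_0,\zeta)$.

**Lemma 8.** *The functions*
$$H_r=F_{W_r},\qquad \bar H_r=F_{S_r,\zeta},\qquad a_r=f_{W_r,\zeta}$$
*form a ladder. Its measure $\nu_\sigma^\varepsilon$, placed on $S_0,\dots,S_n$, converges to $\nu_\sigma$ as $\varepsilon\to0$.*

*Proof.* Write $W_r=(S_r,z_r)$, where $z_r\ge\zeta$. Lemma 5(a) gives
$$\bar H_r-H_r=\frac{z_r-\zeta}{n+1}\,a_r.$$
Condition (L1) is Lemma 5(c), and (L2) is Lemma 5(b).

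By Lemma 5(a), $H_r-H_{r+1}$ is a positive multiple of $f_{W_r,v_{\sigma(r+1)}}$. This function is $\succeq a_r$ by Lemma 5(b). Similarly, $\bar H_r-\bar H_{r+1}$ is a positive multiple of $a_{r+1}$. This proves (L3).

The convergence holds because no $Y_{W_r}$ has an atom at zero, and $Y_{W_0}<0$. ∎

### 5.2 A ladder for a group of samples

**Lemma 9.** *Let $|I|\ge2$. Let $x^0<\dots<x^R$ be a chain of outcomes of the samples in $I$, changing one coordinate at each step. Put*
$$H_r=F^{x^r}_{I,e},\qquad \bar H_r=F^{x^r}_{I,e+1}.$$
*Set $a_r=\bar H_r-H_r$ if this is nonzero, and $a_r=H_r'$ otherwise. These functions form a ladder.*

*Proof.* Let $V$ be one of the lists, with lower bound $\zeta$. Lemma 5 gives
$$
F_{TV}-F_V=\kappa_Vf_{V,\zeta},\qquad f_{TV}\preceq f_{V,\zeta}\preceq f_V,\tag{10}
$$
where $\kappa_V=(\max V-\zeta)/|V|$.

Telescope $\bar H_r-H_r$ by changing one sample at a time. Each term is a nonnegative multiple of a convolution that takes, from each sample, one of the three densities in (10). Hence
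$$\bar H_r'\preceq a_r\preceq H_r'.\tag{11}$$
The difference $\bar H_r-H_r$ vanishes only if every entry of every list equals its lower bound. Otherwise it is everywhere positive. In either case (11) holds, which proves (L1).

Consider a step from $r$ to $r+1$. If no list changes, (L2) and (L3) are trivial. Otherwise one list changes from $V=(Q,y)$ to $V^+=(Q,y')$, with $y<y'$. In this case $a_{r+1}=\bar H_{r+1}-H_{r+1}$.

For the sum over the other samples in $I$, let $\rho$ and $\bar\rho$ be the densities at levels $e$ and $e+1$. Let $\beta\ge0$ be the difference of the corresponding distribution functions. The argument for (11) gives $\bar\rho\preceq\beta\preceq\rho$. Together with (10), this yields
$$
\bar H_r-H_r=\kappa_Vf_{V,\zeta}*\rho+f_{TV}*\beta\ \preceq\ f_{V,\zeta}*\rho,\tag{12}
$$
$$
a_{r+1}=\kappa_{V^+}f_{V^+,\zeta}*\bar\rho+f_{V^+}*\beta\ \succeq\ f_{V^+,\zeta}*\bar\rho.\tag{13}
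$$

The difference $H_r-H_{r+1}$ is a positive multiple of $f_{V,y'}*\rho$. So (12) and Lemma 5(b) give the first half of (L3).

Write $Q=(Q',t)$ with $t=\max Q$. By (9), the difference $\bar H_r-\bar H_{r+1}$ is a nonnegative multiple of
$$
f_{Q',\min(y,t),\min(y',t),\zeta}*\bar\rho\ \preceq\ f_{Q',t,y',\zeta}*\bar\rho=f_{V^+,\zeta}*\bar\rho .
$$
So (13) gives the second half of (L3).

It remains to check (L2). If $\bar H_r\ne H_r$, then (L3) gives
$$
a_r\preceq a_r+(H_r-H_{r+1})=a_{r+1}+(\bar H_r-\bar H_{r+1})\preceq a_{r+1}.
$$
If $\bar H_r=H_r$, then Lemma 5(b) and (11) give $a_r=\bar H_r'\preceq\bar H_{r+1}'\preceq a_{r+1}$. ∎

### 5.3 Merging along a tree

Fix one permutation $\sigma_j$ for each sample.

**Claim.** *Suppose a full binary tree has leaf set $I$, with $|I|\ge2$, and leaf $j$ has depth $e_j$. Then $\bigotimes_{j\in I}\nu^\varepsilon_{\sigma_j}$ is $K_{I,e}$-dominated.*

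We use induction on the tree. Let $I'$ be the set of leaves below either child of the root.

If $I'=\{j\}$, then $e_j=1$. By Lemma 8, $\nu^\varepsilon_{\sigma_j}$ is the measure of a ladder along a chain $(x^r)$, with $\bar H_r=F^{x^r}_{I',e}$.

If $|I'|\ge2$, the induction hypothesis bounds the product over $I'$, on up-sets, by a mixture of $K_{I',e-1}$-measures of chains. Refine these chains so that each step changes one coordinate. By Lemma 9, each resulting measure is the measure of a ladder with $\bar H_r=F^{x^r}_{I',e}$.

Now apply Lemma 7 to every pair of ladders, one from each child, and average. This proves the claim.

Let $k\ge2$. By Kraft's theorem, the condition $\sum_j2^{-d_j}\le1$ provides a binary tree with leaf depths $d_j$. Contracting nodes with one child gives a full tree with depths $e_j\le d_j$. The claim and (5) yield
$$
\Big(\bigotimes_j\nu^\varepsilon_{\sigma_j}\Big)(U)\le\max_UK_{\{1,\dots,k\},d}
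$$
for every nonempty up-set $U$. For $k=1$, this follows directly from $H_r\le\bar H_r$ in Lemma 8.

Let $K(x)=\mathbb P^*(M\le\mu)$. Since $(-\infty,0]$ is closed, the portmanteau theorem gives
$$\limsup_{\varepsilon\to0}K_{\{1,\dots,k\},d}(x)\le K(x).$$
Let $\varepsilon\to0$, and average over the permutations using Lemma 6. For the joint law $\pi$ of the centered data, we obtain
$$\pi(U)\le\max_UK.\tag{14}$$
Taking $U=\{K\le\delta\}$ proves the two-point case.

### 5.4 General distributions

We use the standard two-point reduction, as in [5, 14].

Inequality (14) remains true if some centered variables are identically zero. To see this, give each such variable the values $\pm\eta$ with probability $1/2$. Keep $U$ fixed as a set of low/high patterns, and let $\eta\to0$. The portmanteau theorem again passes the inequality to the limit.

In general, adding the constant $\mu_j-\mathbb EX_{ji}$ to $X_{ji}$ can only decrease $K$. We may therefore assume that $\mathbb EX_{ji}=\mu_j$. Samples with $\mu_j=0$ vanish and can be dropped. If all samples are dropped, then $K=1$.

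A mean-zero law $P$ on $[\zeta_j,\infty)$ is a mixture of the point mass at zero and mean-zero laws on pairs $\{u,v\}$ with $\zeta_j\le u<0<v$. The point mass has weight $P(\{0\})$. If this weight is less than one, the pairs have mixing measure
$$
\frac{(v-u)\,P(du)\,P(dv)}{\int y^+\,P(dy)}.
$$
Choose a component independently for each observation. Given these choices, (14) shows that $\mathbb P(K\le\delta)\le\delta$. Averaging proves that $K$ is a valid p-value.

Finally, $\operatorname{VaR}_\delta(M)>\mu$ implies $K<\delta$. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

For binomial data, a change of scale produces ladders with $\bar H=H$. These can be merged any number of times without loss.

**Lemma 10.** *Let $T_j(m)=\sum_{i=1}^m\gamma_{ji}E_{ji}$ for $0\le m\le n_j$, where $\gamma_{ji}>0$ and the $E_{ji}$ are independent unit exponentials. Let $t_j>0$, and let $N_j\in\{0,\dots,n_j\}$ be independent with*
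$$\mathbb P(N_j\ge m)=\mathbb P(T_j(m)\le t_j).$$
*Define*
$$K(m_1,\dots,m_k)=\mathbb P\Big(\sum_jT_j(m_j)\le\sum_jt_j\Big).$$
*Then $K(N_1,\dots,N_k)$ is a valid p-value.*

*Proof.* Add independent $N(0,\varepsilon^2)$ noise to each $T_j(m)-t_j$. Take any subset of the indices $j$, and any chain of count vectors with unit steps. Let $H_r$ be the distribution function of the corresponding smoothed sum.

Each step adds an independent variable $\gamma E$. Therefore
$$H_r-H_{r+1}=\gamma H_{r+1}',\qquad H_r'\preceq H_{r+1}',$$
where the second relation uses log-concavity. Thus $(H_r,H_r,H_r')$ is a ladder with all $c_r=0$.

Use Lemma 7 to merge the indices one at a time. The product of the $k$ individual ladder measures is then dominated with respect to the smoothed version of $K$. Since $t_j>0$, the $j$th ladder measure converges to the law of $N_j$ as $\varepsilon\to0$, and the smoothed version of $K$ converges to $K$. Apply (5) to $U=\{K\le\delta\}$ and pass to the limit. ∎

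To prove Theorem 2, take $\gamma_{ji}=1/(n_j-i+1)$ and $t_j=-\log(1-p_j)$. By Rényi's representation, $T_j(m)$ is distributed as the $m$th smallest of $n_j$ unit exponentials. Hence the variable $N_j$ in Lemma 10 is $\operatorname{Bin}(n_j,p_j)$, and
$$1-e^{-T_j(m)}\sim\operatorname{Beta}(m,n_j+1-m).$$

Let
$$C=\{s\in[0,\infty)^k:\ g(1-e^{-s_1},\dots,1-e^{-s_k})>g(p)\}.$$
If $C$ is empty, the statistic in Theorem 2 equals one. Otherwise $C$ is convex, is upward closed, and does not contain $t=(t_1,\dots,t_k)$. So there is a nonzero vector $w\ge0$ with $w\cdot s\ge w\cdot t$ on $C$.

The variable $\sum_jw_jT_j(m_j)$ has no atom at $w\cdot t>0$. For observed counts $m$, it follows that
$$
\mathbb P^*\{g(P^*)\le g(p)\}\ge\mathbb P\Big(\sum_jw_jT_j(m_j)\le\sum_jw_jt_j\Big).
$$
The right side is a valid p-value by Lemma 10, applied to $w_jT_j$ and $w_jt_j$ for the indices with $w_j>0$. The left side is therefore valid too. ∎

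## 7. Proof of Proposition 4

This is the usual central limit argument for the Bayesian bootstrap [8]. Fix a sample and drop the index $j$. Let $w_0=0$ and $w_i=\widetilde X_i$, and let $\bar w$ be the average of these $n+1$ numbers.

Finite variance gives $\max_{i\le n}X_i=o(\sqrt n)$ almost surely. Only a bounded number of entries are replaced. Hence, almost surely,
$$
\bar w=\bar X+o(n^{-1/2}),\qquad \frac1n\sum_i(w_i-\bar w)^2\to\sigma^2,\qquad \max_i|w_i-\bar w|=o(\sqrt n).
$$
Writing the Dirichlet weights as normalized exponentials gives
$$
\sqrt n\,(Y_w-\bar w)=\frac{n^{-1/2}\sum_i(w_i-\bar w)(E_i-1)}{n^{-1}\sum_iE_i}.
$$
By Lindeberg's theorem, this converges in law to $N(0,\sigma^2)$, conditionally on the data.

The $k$ posteriors are independent, so $(M-\sum_j\bar X_j)/s_n$ converges conditionally to $N(0,1)$. Convergence of quantiles gives the expansion. The ordinary central limit theorem for $(\sum_j\bar X_j-\mu)/s_n$ then gives the limiting coverage. ∎

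## References

1. H. B. Curry and I. J. Schoenberg. On Pólya frequency functions IV: the fundamental spline functions and their limits. *J. Analyse Math.* 17 (1966), 71–107.
2. M. P. Fay, A. Mateja and M. C. Grieco. Comparing two survival functions at a fixed timepoint. arXiv:2607.28929, 2026.
3. M. P. Fay, M. A. Proschan and E. Brittain. Combining one-sample confidence procedures for inference in the two-sample case. *Biometrics* 71 (2015), 146–156.
4. T. S. Ferguson. A Bayesian analysis of some nonparametric problems. *Ann. Statist.* 1 (1973), 209–230.
5. N. Gaffke. Three test statistics for a nonparametric one-sided hypothesis on the mean of a nonnegative variable. *Math. Methods Statist.* 14 (2005), 451–467.
6. S. Karlin. *Total Positivity*, Vol. I. Stanford University Press, 1968.
7. E. Learned-Miller and P. S. Thomas. A new confidence interval for the mean of a bounded random variable. arXiv:1905.06208, 2019.
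8. A. Y. Lo. A large sample study of the Bayesian bootstrap. *Ann. Statist.* 15 (1987), 360–375.
9. J. Ming, A. Ramdas, Y. Shen, R. Wang and I. Waudby-Smith. A triply efficient finite-sample confidence interval for bounded means. arXiv:2607.18661, 2026.
10. A. Prékopa. On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged)* 34 (1973), 335–343.
11. D. B. Rubin. The Bayesian bootstrap. *Ann. Statist.* 9 (1981), 130–134.
12. J. V. Spertus, M. Sridhar and P. B. Stark. Sequential stratified inference for the mean. Preprint, 2024.
13. G. Taraldsen. Validity of the Behrens–Fisher solution. arXiv:2611.06987, 2026.
14. N. Vlassis and P. S. Thomas. An exact distribution-free test for means of nonnegative random variables. arXiv:2607.08415, 2026.
15. D. Wu, H. Zhu and E. Zhou. A Bayesian risk approach to data-driven stochastic optimization: formulations and asymptotics. *SIAM J. Optim.* 28 (2018), 1588–1612. arXiv:1609.08665.
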